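\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Finiteness of Lagrangian disk fillings of Legendrian knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Legendrian knot in the standard contact 3-sphere bounds only finitely many Lagrangian disks in the 4-ball up to Hamiltonian isotopy. This settles a conjecture of Li and Tange. More generally, a contact 3-manifold with a Liouville cobordism to the standard 3-sphere has only finitely many Liouville fillings.
\end{abstract}

\maketitle

\section{Introduction}

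A ribbon disk in $B^4$ is far from being determined by its boundary. Akbulut \cite{A} found two ribbon disks for one knot which are not smoothly isotopic relative to the boundary. Meier and Zupan \cite{MZ} found knots with infinitely many non-isotopic ribbon disks.

Now let $L$ be a Legendrian link in $(S^3,\xi_{st})$. By a {\it disk filling} of $L$ we mean a properly embedded Lagrangian surface in $(B^4,\omega_{st})$, transverse to $S^3$, whose boundary is $L$ and whose components are disks. Eliashberg and Polterovich \cite{EP} proved that the unknot with $tb=-1$ has a unique disk filling. Li and Tange \cite{LT} constructed a Legendrian knot with two disk fillings whose exteriors are not homeomorphic and, for each $N$, a Legendrian knot with more than $N$ disk fillings up to smooth isotopy relative to the boundary. Capovilla-Searle and Pan \cite{CP} extended the last result to fillings of any Euler characteristic at most $1$. Breen \cite{B} constructed arbitrarily large families of Lagrangian disks with equivalent exteriors and different boundaries. All of these families are finite. In positive genus, Casals and Gao \cite{CG} found Legendrian links with infinitely many exact Lagrangian fillings up to Hamiltonian isotopy.

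Li and Tange conjectured that the Lagrangian ribbon disks bounded by a given Legendrian knot fall into finitely many Lagrangian isotopy classes \cite[Conjecture 1.6]{LT}. In this paper we prove their conjecture. The ribbon hypothesis is not needed, and links are allowed.

\begin{theorem}\label{thm:disks}
Every Legendrian link in $(S^3,\xi_{st})$ has only finitely many disk fillings up to Hamiltonian isotopy relative to the boundary.
\end{theorem}

The same then holds for Lagrangian isotopy and for smooth isotopy. So ``arbitrarily many'' in \cite[Theorem 1.5]{LT} cannot be replaced by ``infinitely many'', even under the finest of these relations. One may also let the Legendrian representative vary.

\begin{corollary}\label{cor:type}
For each smooth knot type, there are only finitely many Lagrangian disks in $(B^4,\omega_{st})$ with Legendrian boundary of that type, up to isotopy through such disks.
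\end{corollary}

Conway, Etnyre and Tosun \cite{CET} showed that the exterior of a disk filling of $L$ fills the contact $(+1)$-surgery along $L$. We deduce Theorem~\ref{thm:disks} from a general result on fillings. Call two Liouville fillings of $(Y,\xi)$ {\it equivalent} if there is a symplectomorphism between their completions which is the identity on $[T,\infty)\times Y$ for some $T$. Equivalent fillings are diffeomorphic relative to the boundary.

\begin{theorem}\label{thm:fillings}
Let $(Y,\xi)$ be a closed contact 3-manifold. If there is a Liouville cobordism with negative end $(Y,\xi)$ and positive end $(S^3,\xi_{st})$, then $(Y,\xi)$ has only finitely many Liouville fillings up to equivalence.
\end{theorem}

Some hypothesis is necessary. A contact 3-manifold can have infinitely many non-homeomorphic Stein fillings \cite{OS}, and by recent work of Ozbagci \cite{O} these can all be rational homology balls. A contact $(+1)$-surgery is undone by a Legendrian surgery \cite{DG}, so Theorem~\ref{thm:fillings} has the following consequence.

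\begin{corollary}
Contact $(+1)$-surgery along any Legendrian link in $(S^3,\xi_{st})$ has only finitely many Liouville fillings, and hence finitely many Stein fillings, up to equivalence.
\end{corollary}

The use of holomorphic foliations to study fillings goes back to Gromov \cite{Gr}; see also \cite{EP} and \cite{W}. We glue every filling of $Y$ to one fixed cap and obtain $S^2\times S^2$, with its two foliations by holomorphic spheres. Nothing is known about the leaves inside the filling. In the cap, however, exactness of the cobordism prevents them from breaking, so the foliations restricted to the cap form a precompact family. We then show that fillings with nearby foliations are equivalent. The convergence is only $C^0$ across the leaves, and we use quasiconformal maps to deal with this.

The number in Theorem~\ref{thm:disks} has no bound independent of $L$, even if one only counts fundamental groups of exteriors. The next statement contains \cite[Theorems 1.2 and 1.5]{LT}. It is a short consequence of a computation made there.

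\begin{theorem}\label{thm:many}
For every $N\ge1$ there is a Legendrian knot with $N+1$ disk fillings whose exteriors have pairwise non-isomorphic fundamental groups.
\end{theorem}

Our proof of Theorem~\ref{thm:disks} gives no explicit bound, and it does not apply in positive genus. We leave the following open.

\begin{question}
Does every Legendrian link in $(S^3,\xi_{st})$ have only finitely many orientable exact Lagrangian fillings up to smooth isotopy?
\end{question}

\section{Preliminaries}

\subsection{}
Let $\sigma$ be a round area form on $S^2=\C\cup\{\infty\}$. In $S^2\times S^2$ put $S_1=S^2\times\{\infty\}$, $S_2=\{\infty\}\times S^2$ and $\Delta=S_1\cup S_2$. We identify each $S_i$ with $S^2$.

\begin{theorem}[\cite{Gr}; see {\cite[Sections 9.4 and 9.5]{MS}}]\label{thm:gromov}\
\begin{enumerate}
\item Suppose that the complement of a compact set $K$ in a connected exact symplectic 4-manifold is identified symplectically with the complement of a closed round ball in $\C^2$. Then the manifold is symplectomorphic to $\C^2$, by a map agreeing with this identification outside any given neighborhood of $K$.
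\item Let $J$ be an almost complex structure on $S^2\times S^2$ compatible with $\sigma\oplus\sigma$. The $J$-spheres homologous to $S_2$ are the fibers of a smooth fibration, and so are those homologous to $S_1$. A fiber of the first meets a fiber of the second exactly once, transversely.
\item The group of compactly supported symplectomorphisms of $\C^2$ is contractible.
\end{enumerate}
\end{theorem}

If $S_1$ and $S_2$ are $J$-holomorphic, we write the fibrations in (2) as maps $f,g\colon S^2\times S^2\to S^2$ with $f|_{S_1}=\mathrm{id}$ and $g|_{S_2}=\mathrm{id}$. Then $(f,g)$ is a diffeomorphism, and
\begin{equation}\label{eq:positive}
f^*\sigma(v,Jv)\ge0,\quad\text{with equality only if } v\in\ker df.
\end{equation}
The same holds for $g$.

\subsection{}\label{sub:curves}
We need Fish's local version of Gromov compactness.

\begin{theorem}[{\cite[Theorem A]{F}}]\label{thm:fish}
Let $(P,J)$ be a compact almost Hermitian manifold with boundary. Let $C_n$ be compact $J$-curves in $P$ without constant components, with $\partial C_n\subset\partial P$, and with bounded area and genus. Then there is a subsequence such that, for some arbitrarily small $\delta>0$, the parts of $C_n$ at distance at least $\delta$ from $\partial P$ converge in the sense of Gromov to a compact nodal $J$-curve.
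\end{theorem}

We also use positivity of intersections in dimension four \cite[Section 2.6 and Appendix E]{MS}. Let $u,u'$ be proper nonconstant $J$-holomorphic maps from connected Riemann surfaces, with different images. Then the images meet in isolated points. The local intersection number at such a point $y$ is at least $1$. It equals $1$ only if $y$ has one preimage under each map and the maps are immersed and transverse there. This number is determined by the intersections of the curves with the boundary of a small ball about $y$. Hence it {\it persists}: if $C_n$ and $C_n'$ converge near $y$ to $u$ and $u'$, it equals the intersection number of $C_n$ and $C_n'$ in that ball for large $n$.

\subsection{}\label{sub:qc}
The {\it dilatation} of an orientation-preserving real linear isomorphism $\ell$ between Hermitian lines is $\|\ell\|^2/\det\ell$. The maps $\ell$ and $\ell^{-1}$ have the same dilatation. We use three classical facts; see \cite{Ah}, \cite{AB} and \cite{ES}.
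\begin{enumerate}
\item A smooth Beltrami differential on $S^2$ of norm less than $1$ is the Beltrami differential of a unique orientation-preserving diffeomorphism fixing $0,1,\infty$. A smooth family of differentials gives a smooth family of diffeomorphisms.
\item The $K$-quasiconformal homeomorphisms of $S^2$ fixing $0,1,\infty$ form a compact set under uniform convergence.
\item A quasiconformal homeomorphism of $S^2$ which is holomorphic off a closed set of measure zero is a M\"obius transformation.
\end{enumerate}

\subsection{}\label{sub:fillings}
Fix a contact form $\alpha$ on $(Y,\xi)$. The completion $\widehat W$ of a Liouville filling $(W,\lambda)$ contains the whole symplectization $(\R\times Y,e^t\alpha)$. So, without changing $\widehat W$, we may assume that $\lambda|_Y=\alpha$ and $\widehat W=W\cup([0,\infty)\times Y)$.

An almost complex structure $J$ on $\R\times Y$ is {\it cylindrical} if it is $\R$-invariant, sends $\partial_t$ to the Reeb field, and restricts to a $d\alpha$-compatible structure on $\xi$. Then $\alpha\circ J=dt$, and
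\begin{equation}\label{eq:cyl}
d(\kappa\alpha)(v,Jv)=\kappa'\big(dt(v)^2+\alpha(v)^2\big)+\kappa\,d\alpha(v,Jv)
\end{equation}
for any function $\kappa(t)$. The next lemma is a one-parameter form of Eliashberg's method for turning weak fillings into strong ones \cite{El}.

\begin{lemma}\label{lem:moser}
Let $(W,\lambda)$ and $(W',\lambda')$ be Liouville fillings of $(Y,\xi)$. Let $\Psi\colon\widehat W\to\widehat W'$ be a diffeomorphism equal to the identity on $[3,\infty)\times Y$. Suppose that on $W\cup([0,4]\times Y)$ the forms $d\lambda$ and $\Psi^*d\lambda'$ are joined by a piecewise linear path of exact symplectic forms, all taming a fixed cylindrical $J$ on $[3,4]\times Y$. Then $W$ and $W'$ are equivalent.
\end{lemma}

\begin{proof}
After reparametrizing, write the path as $d\beta_s$ with $\beta_s$ smooth in $s$, $\beta_0=\lambda$ and $\beta_1=\Psi^*\lambda'$. Let $\chi(t)\ge 0$ be a cutoff function on $\widehat W$, equal to $1$ on $W$ and for $t\le3.5$, and to $0$ for $t\ge3.9$. Let $\kappa(t)$ be nondecreasing, equal to $0$ on $W$ and for $t\le3.1$, and to $e^t$ for $t\ge3.5$. For a constant $R>0$ put
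\[
\gamma_s=\chi\beta_s+R\kappa\alpha.
\]
By \eqref{eq:cyl}, $d\gamma_s$ tames $J$ for $3\le t\le3.5$. If $R$ is large, it also tames $J$ for $t\ge3.5$, for all $s$. So the forms $d\gamma_s$ are symplectic on $\widehat W$, and $\gamma_s$ is independent of $s$ for $t\ge3.9$. Moser's argument gives a compactly supported diffeomorphism $m$ with $m^*d\gamma_1=d\gamma_0$.

For $t\ge3$ both $\gamma_0$ and $\gamma_1$ equal $k(t)\alpha$, where $k=\chi e^t+R\kappa$. We have $k,k'>0$ by \eqref{eq:cyl}. Define a diffeomorphism $\theta$ of $\widehat W$ by $\theta(t,y)=(\log k(t),y)$ for $t\ge3$, and by the identity elsewhere. Then $\gamma_0=\theta^*\lambda$ and $\gamma_1=\theta^*\Psi^*\lambda'$. Hence $\Psi\circ\theta\circ m\circ\theta^{-1}$ is an equivalence.
\end{proof}

\section{Limits of holomorphic foliations}\label{sec:limits}

Let $(Z,\lambda)$ be a Liouville cobordism from $(Y,\xi)$ to $(S^3,\xi_{st})$, and put $\alpha=\lambda|_Y$. We enlarge $Z$ along its positive end. We may then assume that $Y$ has a collar $([0,4]\times Y,e^t\alpha)$ disjoint from the positive boundary, and that the positive boundary carries the contact form of the boundary of a large round ball $B\subset\C^2$. Choose the area of $\sigma$ so large that $(S^2\times S^2)\setminus\Delta$ is symplectically an open bidisk containing $B$. Define the cap
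\[
M=Z\cup\big((S^2\times S^2)\setminus\operatorname{int}B\big).
\]
Its symplectic form $\omega$ has a primitive on $M\setminus\Delta$ which extends $\lambda$. For $0<c<4$ put $M_c=M\setminus([0,c]\times Y)$.

Fix a compatible almost complex structure $J$ on $M$ which is cylindrical on the collar. We also require $J$ to be the product complex structure on $(O\times S^2)\cup(S^2\times O)$, where $O$ is a small open disk about $\infty$.

Let $(W_n,\lambda_n)$ be any sequence of Liouville fillings of $Y$, normalized as in Subsection~\ref{sub:fillings}, and let $(X_n,\omega_n)=W_n\cup M$. By Theorem~\ref{thm:gromov}(1), $X_n$ is symplectomorphic to $S^2\times S^2$ by a map which is the identity near $\Delta$. In particular $X_n\setminus\Delta$ is contractible. Extend $J$ to a compatible structure $J_n$ on $X_n$, and let
\[
\Phi_n=(f_n,g_n)\colon X_n\to S^2\times S^2
\]
be the diffeomorphism given by the two fibrations. Put $E_n=\ker df_n$ and $F_n=\ker dg_n$. We study these objects on $M_1$, where $J_n=J$.

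\begin{lemma}\label{lem:leaves}
Let $C_n$ be a fiber of $f_n$, for $n$ in an infinite set. Along a subsequence, $C_n\cap M_1$ converges on compact sets, smoothly and with multiplicity one, to a connected properly embedded $J$-curve $C\subset M_1$ which meets $S_1$ in exactly one point. The same holds for fibers $C_n'$ of $g_n$, with $S_2$ in place of $S_1$. Two such limits $C$ and $C'$ along a common subsequence meet at most once, and transversely.
\end{lemma}

\begin{proof}
Choose $c\in(0,1)$ with $\{c\}\times Y$ transverse to every $C_n$. The curves $C_n\cap\overline{M_c}$ have genus zero and area at most $\int_{S^2}\sigma$. By Theorem~\ref{thm:fish}, a subsequence has a nodal limit whose boundary lies outside $\overline{M_1}$. Normalize this limit, discard its constant components, and restrict to the preimage of $M_1$. We get a proper $J$-holomorphic map $u\colon\Sigma\to M_1$, nonconstant on every component, whose image is the limit of the sets $C_n\cap M_1$. The image meets $S_1$, since each $C_n$ does.

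First we show that every component $\Sigma_0$ of $\Sigma$ meets $u^{-1}(\Delta)$. Suppose not. Choose a regular value $c'>1$ of $t\circ u$ so close to $1$ that the compact surface $\Sigma_1=\Sigma_0\cap u^{-1}(\overline{M_{c'}})$ is not empty. If $\nu$ is an outward normal along $\partial\Sigma_1$, then $j\nu$ orients $\partial\Sigma_1$, and $\alpha(du(j\nu))=dt(du(\nu))<0$. Since $\lambda$ extends to a primitive of $\omega$ on $M\setminus\Delta$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
0<\int_{\Sigma_1}u^*\omega=e^{c'}\int_{\partial\Sigma_1}u^*\alpha\le0,
\end{equation}
a contradiction.

Next we show that $\Sigma$ is connected, that $u(\Sigma)$ meets $S_1$ in exactly one point, and that $u(\Sigma)$ is either equal to $S_2$ or disjoint from it. For $z\in O$ we have $f_n^{-1}(z)=\{z\}\times S^2$. If infinitely many $C_n$ are of this form, the claims are clear. Otherwise $u$ misses $O\times S^2$. Then it misses $S_2$, and no component of $\Sigma$ maps into $S_1$, because such a component would map onto $S_1$. So every component has positive intersection number with $S_1$. These intersections persist and $C_n\cdot S_1=1$, so the claims follow.

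The same arguments apply to the limit $u'\colon\Sigma'\to M_1$ of fibers $C_n'$ of $g_n$ along a further subsequence. Its image is equal to $S_1$ or disjoint from $S_1$, so it differs from $u(\Sigma)$. Since $C_n$ and $C_n'$ meet once and transversely, the local intersection numbers of $u$ and $u'$ add up to at most $1$.

Now let $y\in u(\Sigma)$ be arbitrary. Choose $y_n\in C_n$ tending to $y$, and let $C_n'$ be the fiber of $g_n$ through $y_n$. Then $u$ and $u'$ meet at $y$, with local intersection number exactly $1$. So $u^{-1}(y)$ is a single point, at which $u$ is an immersion. Thus $u$ is an embedding, and by symmetry so is $u'$. The curves $C_n\cap M_1$ are minimal surfaces for the metric $\omega(\cdot,J\cdot)$, and they converge with multiplicity one to a smooth surface. By Allard's regularity theorem \cite{Al}, the convergence is smooth.
\end{proof}

\begin{lemma}\label{lem:converge}
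After passing to a subsequence, $f_n$, $g_n$, $E_n$ and $F_n$ converge uniformly on compact subsets of $M_1$. The limit plane fields are everywhere transverse to each other, and the limit map $(f,g)\colon M_1\to S^2\times S^2$ is injective.
\end{lemma}

\begin{proof}
Let $C$ and $\widetilde C$ be limits of fibers $C_n$ and $\widetilde C_n$ of $f_n$ along a common subsequence. We claim that they are disjoint or equal. Otherwise they have an isolated intersection point, which persists. Then $C_n$ meets $\widetilde C_n$ for large $n$, so $C_n=\widetilde C_n$ and $C=\widetilde C$, a contradiction.

Suppose that $x_n$ and $\tilde x_n$ both tend to $x\in M_1$. Along a subsequence, the fibers of $f_n$ through them converge to curves through $x$, and so to the same curve $C$. Hence $f_n(x_n)$ and $f_n(\tilde x_n)$ both tend to the point $C\cap S_1$, while $E_n(x_n)$ and $E_n(\tilde x_n)$ both tend to $T_xC$. This applies to every infinite set of indices, so $f_n$ and $E_n$ are equicontinuous on compact sets. The same holds for $g_n$ and $F_n$. The Arzel\`a--Ascoli theorem gives the subsequence, and Lemma~\ref{lem:leaves} gives transversality.

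Suppose that $f(x)=f(\tilde x)$ and $g(x)=g(\tilde x)$. Take limits of the fibers of $f_n$ and $g_n$ through $x$ and $\tilde x$, along a common subsequence. The two limits for $f_n$ meet $S_1$ at the same point, so they are one curve $C$. Likewise the two limits for $g_n$ are one curve $C'$. Both $x$ and $\tilde x$ lie in $C\cap C'$, so $x=\tilde x$.
\end{proof}

We have no bound on the size of $df_n$. We can, however, bound its dilatation. This is an almost complex analogue of the $\lambda$-lemma for holomorphic motions \cite{MSS}.

\begin{lemma}\label{lem:dilatation}
On each compact subset of $M_1$, the dilatations of $df_n\colon TM/E_n\to TS^2$ and $dg_n\colon TM/F_n\to TS^2$ are bounded independently of $n$.
\end{lemma}

\begin{proof}
Suppose that, along a subsequence, the dilatation of $df_n$ at $x_n$ tends to infinity and $x_n\to x\in M_1$. We may assume that the fibers $C_n$ through $x_n$ converge to $C$ as in Lemma~\ref{lem:leaves}. Since $C$ is connected, some embedded disk in $C$ contains both $x$ and $C\cap S_1$ in its interior. Parametrize this disk, and the nearby disks in $C_n$, holomorphically by the unit disk $\mathbb D$. Trivialize their complex normal bundles. We make these choices so that they converge smoothly on compact subsets of $\mathbb D$.

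For a vector $v\in T_{f_n(x_n)}S^2$, let $s_v$ be the normal field along $C_n$ with $df_n(s_v)=v$. It is the variation of a family of $J$-curves, so it solves the linearized Cauchy--Riemann equation. In our trivialization this reads
\[
\bar\partial s_v=a_ns_v+b_n\bar s_v,
\]
where $a_n$ and $b_n$ are bounded on compact subsets of $\mathbb D$, uniformly in $n$.

Let $v$ be a unit vector, and put $\tau=\tau_1+i\tau_2=s_{iv}/s_v$. If $\ell$ denotes the map $v\mapsto s_v$ at a point of $\mathbb D$, then $\tau_2=\det\ell/|\ell v|^2>0$. We compute
\[
2\bar\partial\tau=2b_n\frac{\bar s_v}{s_v}(\bar\tau-\tau)=(c_1+ic_2)\tau_2,
\]
with real functions $c_1,c_2$ bounded by $4|b_n|$. In real coordinates,
\[
\partial_1\tau_1-\partial_2\tau_2=c_1\tau_2,\qquad \partial_2\tau_1+\partial_1\tau_2=c_2\tau_2.
\]
Eliminating $\tau_1$ gives
\[
\partial_1(\partial_1\tau_2-c_2\tau_2)+\partial_2(\partial_2\tau_2+c_1\tau_2)=0.
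\]
This is an elliptic equation in divergence form whose coefficients are bounded on compact sets, uniformly in $n$ and $v$. So its positive solution $\tau_2$ satisfies Harnack's inequality with a uniform constant \cite[Theorem 8.20 and Corollary 8.21]{GT}.

At the point $C_n\cap S_1$ the map $\ell$ is complex linear, because $f_n|_{S_1}$ is the identity. So $\tau_2=1$ there. Hence $\tau_2\ge1/K$ at $x_n$, for a constant $K$ independent of $n$ and $v$. This says that $\ell=(df_n)^{-1}$ has dilatation at most $K$ at $x_n$, a contradiction. The proof for $g_n$ is the same.
\end{proof}

\section{Finitely many Liouville fillings}

We keep the notation of Section~\ref{sec:limits}. Along the subsequence of Lemma~\ref{lem:converge}, the maps $\Phi_{n+1}^{-1}\circ\Phi_n$ are $C^0$-close to the identity on compact subsets of $M_1$. We will correct them to be the identity on $\overline{M_3}$, one coordinate at a time.

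\begin{lemma}\label{lem:extend}
Let $U\subset M_1$ be open and let $Q\subset U$ be compact. Let $\Theta_n=(p_n,q_n)\colon X_n\to S^2\times S^2$ be diffeomorphisms, and let $p_n'\colon U\to S^2$ be smooth maps. Assume the following.
\begin{enumerate}
\item Uniformly on $U$ we have $p_n\to p$, $p_n'\to p$ and $q_n\to q$, where $\Theta=(p,q)$ is injective.
\item In $U$ the fibers of $q_n$ are $J$-curves. The restrictions of $p_n$ and $p_n'$ to them are orientation-preserving local diffeomorphisms with dilatation at most a constant $K$.
\end{enumerate}
Then for large $n$ there is a map $\tilde p_n\colon X_n\to S^2$, equal to $p_n'$ on $Q$, such that $(\tilde p_n,q_n)$ is a diffeomorphism.
\end{lemma}

\begin{proof}
By invariance of domain, $\Theta$ is a homeomorphism onto an open set. Let $V$ be a finite union of small open metric balls in $S^2\times S^2$, with $\Theta(Q)\subset V$ and $\overline V\subset\Theta(U)$. Note that $\partial V$ meets each slice $S^2\times\{w\}$ in a set of measure zero. By a degree argument, a fixed neighborhood of $\overline V$ lies in $\Theta_n(U)$ for all large $n$. On this neighborhood define
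\[
\varphi_{n,w}(z)=p_n'\big(\Theta_n^{-1}(z,w)\big).
\]
By (1), $\varphi_{n,w}(z)\to z$ uniformly in $(z,w)$. By (2), $\varphi_{n,w}$ is an orientation-preserving local diffeomorphism with dilatation at most $K^2$. Let $\mu_{n,w}$ be its Beltrami differential.

Let $\chi_n\colon S^2\times S^2\to[0,1]$ be smooth, equal to $1$ on $\overline V$, and supported in the $1/n$-neighborhood of $V$. Let $\psi_{n,w}$ be the diffeomorphism of $S^2$ which fixes $0,1,\infty$ and has Beltrami differential $\chi_n(\cdot,w)\mu_{n,w}$. It is $K^2$-quasiconformal and depends smoothly on $w$. The composition
\[
k_{n,w}=\varphi_{n,w}\circ\psi_{n,w}^{-1}
\]
is holomorphic on $\psi_{n,w}(V_w)$, where $V_w=\{z:(z,w)\in V\}$.

We claim that $\psi_{n,w}(z)\to z$ uniformly in $(z,w)$. By the compactness in Subsection~\ref{sub:qc}, it suffices to consider a subsequence with $w_n\to w$ and $\psi_{n,w_n}\to\psi$, and to show that the quasiconformal map $\psi$ is the identity. If $(z,w)\notin\overline V$, then $\psi_{n,w_n}$ is holomorphic on a fixed neighborhood of $z$ for large $n$, and so is $\psi$. If $(z,w)\in V$, then the maps $k_{n,w_n}$ are holomorphic on a fixed neighborhood of $\psi(z)$ and converge there to $\psi^{-1}$. So $\psi$ is again holomorphic near $z$. Thus $\psi$ is holomorphic off a closed set of measure zero. It is therefore a M\"obius transformation fixing $0,1,\infty$, which proves the claim.

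It follows that, on each compact subset of $V$, the map $k_{n,w}(z)$ is holomorphic in $z$ for large $n$ and tends uniformly to $z$. By Cauchy's estimates its $z$-derivatives converge as well. Fix a cutoff function $\chi$ with compact support in $V$ which equals $1$ near $\Theta(Q)$. Using the round metric, put
\[
\tilde k_{n,w}(z)=\exp_z\big(\chi(z,w)\exp_z^{-1}k_{n,w}(z)\big),
\]
and $\tilde k_{n,w}(z)=z$ off the support of $\chi$. Then $\tilde k_{n,w}\to\mathrm{id}$ in $C^1(S^2)$, uniformly in $w$. So for large $n$ every $\tilde k_{n,w}$ is a diffeomorphism. Define $\tilde p_n$ by
\[
\tilde p_n\big(\Theta_n^{-1}(z,w)\big)=\tilde k_{n,w}\big(\psi_{n,w}(z)\big).
\]
Then $(\tilde p_n,q_n)$ is a diffeomorphism. For large $n$ and $(z,w)\in\Theta_n(Q)$ we have $\chi(\psi_{n,w}(z),w)=1$, so the right-hand side is $\varphi_{n,w}(z)$. Hence $\tilde p_n=p_n'$ on $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fillings}]
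Suppose that the fillings $W_n$ are pairwise inequivalent. Pass to the subsequence of Lemma~\ref{lem:converge} and renumber it. For large $m$ and $n$, the complex line fields $E_m$ and $F_n$ are uniformly transverse on $\overline{M_{3/2}}$. The projections $F_n\to TM/E_m$ and $E_m\to TM/F_n$ are then complex linear isomorphisms. By Lemma~\ref{lem:dilatation}, the maps $df_m|_{F_n}$ and $dg_n|_{E_m}$ preserve orientation and have uniformly bounded dilatation there.

Apply Lemma~\ref{lem:extend} with
\[
U=M_{3/2},\quad Q=\overline{M_2},\quad (p_n,q_n)=(f_n,g_n),\quad p_n'=f_{n+1}.
\]
We get $\tilde f_n$, equal to $f_{n+1}$ on $\overline{M_2}$, such that $(\tilde f_n,g_n)$ is a diffeomorphism. Apply the lemma again with
\[
U=M_2,\quad Q=\overline{M_3},\quad (p_n,q_n)=(g_n,\tilde f_n),\quad p_n'=g_{n+1}.
\]
We get $\tilde g_n$, equal to $g_{n+1}$ on $\overline{M_3}$, such that $(\tilde f_n,\tilde g_n)$ is a diffeomorphism. Fix a large $n$. The diffeomorphism
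\[
\Psi=\Phi_{n+1}^{-1}\circ(\tilde f_n,\tilde g_n)\colon X_n\to X_{n+1}
\]
is the identity on $\overline{M_3}$.

Call a symplectic form on $X_n$ {\it admissible} if it tames $J$ on $\overline{M_3}$. We will join $\omega_n$ to $\Psi^*\omega_{n+1}$ through admissible forms. Write
\[
\eta=f_n^*\sigma,\qquad \tilde\eta=\tilde f_n^*\sigma,\qquad \zeta=g_n^*\sigma,\qquad \tilde\zeta=\tilde g_n^*\sigma.
\]
On $\overline{M_3}$ these forms satisfy \eqref{eq:positive}, with kernels $E_n$, $E_{n+1}$, $F_n$ and $F_{n+1}$. So a nonnegative combination of them tames $J$ there, provided that it involves at least one of $\eta,\tilde\eta$ and at least one of $\zeta,\tilde\zeta$. The 4-forms $\eta\wedge\zeta$, $\tilde\eta\wedge\zeta$ and $\tilde\eta\wedge\tilde\zeta$ vanish nowhere on $X_n$. They are positive on $\overline{M_3}$, and hence everywhere.

For a large constant $R$, consider the piecewise linear path with vertices
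\[
\omega_n,\quad \eta+R\zeta,\quad \tilde\eta+R\zeta,\quad R\tilde\eta+\zeta,\quad R\tilde\eta+\tilde\zeta,\quad \Psi^*\omega_{n+1}.
\]
The forms on the first segment tame $J_n$ on all of $X_n$, and those on the last segment tame $\Psi^*J_{n+1}$. On the second segment put $\eta_s=(1-s)\eta+s\tilde\eta$. Since $\eta_s\wedge\zeta>0$, we have
\[
(\eta_s+R\zeta)^2=\eta_s^2+2R\,\eta_s\wedge\zeta>0
\]
for all $s\in[0,1]$ once $R$ is large. The fourth segment is treated in the same way. The third consists of forms $a\tilde\eta+b\zeta$ with $a,b>0$, whose square is $2ab\,\tilde\eta\wedge\zeta>0$. So the whole path is admissible.

These forms are exact on $W_n\cup([0,4]\times Y)$, which lies in the contractible set $X_n\setminus\Delta$. Restrict $\Psi$ to this domain and extend it by the identity to a diffeomorphism $\widehat W_n\to\widehat W_{n+1}$. By Lemma~\ref{lem:moser}, $W_n$ and $W_{n+1}$ are equivalent. This is a contradiction.
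\end{proof}

\begin{remark}
Exactness of the cobordism was used in \eqref{eq:stokes}, and it cannot be dropped. Removing a neighborhood of a Lagrangian torus from $B^4$ gives a strong symplectic cobordism from $(T^3,\cos\theta\,dq_1+\sin\theta\,dq_2)$ to $(S^3,\xi_{st})$, where $q\in\R^2/\mathbb Z^2$. For $k\in\mathbb Z$, let $\gamma_k'(\theta)=\frac k\pi\cos\theta\,(-\sin\theta,\cos\theta)$. Then $(q,\theta)\mapsto(q+\gamma_k(\theta),\theta)$ is a contactomorphism of $T^3$. Changing the boundary identification of the disk cotangent bundle $W$ of $T^2$ by these maps gives infinitely many inequivalent fillings. They are distinguished by the kernel of $H_1(T^3)\to H_1(W)$.
\end{remark}

\section{Finitely many Lagrangian disks}

A Lagrangian disk can be viewed as the cocore of a Weinstein handle \cite{CET}, \cite{EGL}. We go through this construction, because we need the handle to be the same for all disk fillings of $L$. We write as if $L$ were a knot. For a link, use one handle for each component.

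On $\R^2\times\R^2$ consider the Liouville form $\lambda_H=2x\cdot dy+y\cdot dx$. Its Liouville flow is $\phi_H^t(x,y)=(e^{2t}x,e^{-t}y)$. Put
\[
H_\epsilon=\{|x|\le1,\ |y|\le\epsilon\},\qquad \partial_+H_\epsilon=\{|x|=1,\ |y|\le\epsilon\}.
\]
Let $\lambda_{st}$ be the radial Liouville form on $\C^2$. By the Legendrian neighborhood theorem for contact forms \cite{Ge}, for some $\epsilon_0$ there is an embedding $e\colon\partial_+H_{\epsilon_0}\to S^3$ which preserves the contact forms and sends $\{y=0\}$ to $L$. Extend $e$ by the Liouville flows, for a short negative time and all positive time. Then $e^*\lambda_{st}=\lambda_H$, and $e$ sends $\{y=0\}$ into the radial cone over $L$. We fix $e$ and $\epsilon_0$.

Let $D$ be a disk filling of $L$. Near $L$ it is a graph $y=dh(x)$ in these coordinates, where $h$ and $dh$ vanish on $|x|=1$. Cutting $h$ off in a thin collar of $|x|=1$ is an exact Lagrangian isotopy fixing $L$. So we may assume that $D$ agrees with the cone near $S^3$. Let $\widehat D\subset\C^2$ be $D$ extended by the cone.

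\begin{lemma}\label{lem:handle}
There are a primitive $\lambda_D$ of $\omega_{st}$ on $\C^2$ and an embedding $e_D\colon H_{\epsilon_0}\to B^4$ with the following properties. The form $\lambda_D$ equals $\lambda_{st}$ outside a compact subset of $\operatorname{int}B^4$. The map $e_D$ sends $\{y=0\}$ onto $D$, agrees with $e$ near $\partial_+H_{\epsilon_0}$, and satisfies $e_D^*\lambda_D=\lambda_H$.
\end{lemma}

\begin{proof}
By the relative Weinstein neighborhood theorem, for a small $\epsilon$ depending on $D$ there is a symplectic embedding $e'\colon H_{2\epsilon}\to B^4$ which sends $\{y=0\}$ onto $D$ and agrees with $e$ near $\partial_+H_{2\epsilon}$. We have $e'^*\lambda_{st}-\lambda_H=dG$, where $G$ vanishes near $\partial_+H_{2\epsilon}$. Let $\chi(y)$ equal $1$ for $|y|\le\epsilon$ and $0$ near $|y|=2\epsilon$. Put $\lambda_D=\lambda_{st}-d\big((\chi G)\circ e'^{-1}\big)$, and let $\phi_D^t$ be its Liouville flow.

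It remains to replace $\epsilon$ by $\epsilon_0$. Together $e'$ and $e$ give an embedding $e''$ of
\[
P=H_\epsilon\cup\bigcup_{t\ge0}\phi_H^t(\partial_+H_{\epsilon_0})
\]
which pulls $\lambda_D$ back to $\lambda_H$. The set $P$ is forward invariant under $\phi_H^t$, and it contains $\phi_H^T(H_{\epsilon_0})$ for $T>\log(\epsilon_0/\epsilon)$. So $e_D=\phi_D^{-T}\circ e''\circ\phi_H^T$ has the required properties.
\end{proof}

Fix a smooth nondecreasing function $\beta$ on $[0,\epsilon_0^2]$ such that $\beta(0)<0$, $\beta=1$ near $\epsilon_0^2$, and $\beta'>0$ wherever $\beta<1$. Define
\[
W_D=B^4\setminus e_D\big(\{|x|^2>\beta(|y|^2)\}\big),\qquad Z_D=\C^2\setminus\operatorname{int}W_D.
\]
The derivative of $|x|^2-\beta(|y|^2)$ along the Liouville field is $4|x|^2+2|y|^2\beta'(|y|^2)$. This is positive where $|x|^2=\beta(|y|^2)$. So $(W_D,\lambda_D)$ is a Liouville domain.

For two disk fillings $D$ and $D'$, define $\iota\colon Z_D\to Z_{D'}$ by the identity outside $B^4$ and by $e_{D'}\circ e_D^{-1}$ on the handle. It is a diffeomorphism which preserves the Liouville forms and sends $\widehat D$ to $\widehat D'$. These maps identify all the boundaries $\partial W_D$ with one contact manifold $Y$. The part of $Z_D$ inside the ball of radius $2$ is a Liouville cobordism from $Y$ to $(S^3,\xi_{st})$.

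\begin{proposition}\label{prop:reduce}
If $W_D$ and $W_{D'}$ are equivalent fillings of $Y$, then $D$ is carried to $D'$ by a Hamiltonian isotopy with compact support in $\operatorname{int}B^4$.
\end{proposition}

\begin{proof}
The surface $\widehat D$ is invariant under $\phi_D^t$ and disjoint from $W_D$. Every other point of $Z_D$ flows backward into $W_D$, because $|y|$ grows exponentially under the backward flow in the handle. So the flow identifies $\widehat W_D$ with $\C^2\setminus\widehat D$, and $[T,\infty)\times Y$ with $\phi_D^T(Z_D)\setminus\widehat D$.

An equivalence is therefore a symplectomorphism $\C^2\setminus\widehat D\to\C^2\setminus\widehat D'$ which equals $\iota$ on $\phi_D^T(Z_D)\setminus\widehat D$. The set $\phi_D^T(Z_D)$ is a neighborhood of $\widehat D$ and of infinity. So the equivalence extends, by $\iota$, to a compactly supported symplectomorphism of $\C^2$ which sends $\widehat D$ to $\widehat D'$. By Theorem~\ref{thm:gromov}(3), this is the time-one map of a compactly supported Hamiltonian isotopy. Conjugating by a dilation, we see that for small $c>0$ the surfaces $c\widehat D$ and $c\widehat D'$ are related by a Hamiltonian isotopy with compact support in $\operatorname{int}B^4$.

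Finally, $r\widehat D$ for $c\le r\le1$ is a Lagrangian isotopy which is stationary outside a ball of radius less than $1$. Each component of $r\widehat D$ is a plane whose part outside that ball is connected. So the closed 1-forms which generate the isotopy have primitives vanishing outside that ball. Hence the isotopy is induced by a Hamiltonian with compact support in $\operatorname{int}B^4$. The same holds for $D'$, and we concatenate the three isotopies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disks}]
By Theorem~\ref{thm:fillings}, the fillings $W_D$ of $Y$ fall into finitely many equivalence classes. Now apply Proposition~\ref{prop:reduce}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:type}]
A Legendrian knot with a disk filling has $tb=-1$ \cite{Ch}. Colin, Giroux and Honda \cite{CGH} proved that the Legendrian knots in $(S^3,\xi_{st})$ with a given knot type and a given $tb$ form finitely many Legendrian isotopy classes. Choose representatives $L_1,\dots,L_m$.

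Given a disk $D$, take a contact isotopy moving $\partial D$ to some $L_i$. Lift it to a homogeneous Hamiltonian isotopy of $\C^2\setminus\{0\}$, and cut the Hamiltonian off near the origin. The images of $\widehat D$ are cones outside one large ball. Shrinking this ball into $B^4$, we obtain an isotopy from $D$ to a disk filling of $L_i$, through Lagrangian disks with Legendrian boundary. Theorem~\ref{thm:disks} finishes the proof.
\end{proof}

\section{Arbitrarily many non-homeomorphic exteriors}

Li and Tange \cite[Section 4]{LT} exhibit two disk fillings $D_{22}$ and $D_{12}$ of a Legendrian knot $L$ of type $\overline{9_{46}}\sharp\overline{9_{46}}$, and compute the Alexander polynomials of the groups of their exteriors. For a suitable orientation of $L$ these are, up to units,
\[
(2t-1)^2\qquad\text{and}\qquad(2t-1)(t-2).
\]

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Let $\mathcal L$ be the Legendrian connected sum of $N$ copies of the oriented knot $L$. It is obtained from their split union by $N-1$ Lagrangian saddle cobordisms \cite{EHK}. So for $0\le k\le N$ it has a disk filling which is the boundary connected sum of $k$ copies of $D_{22}$ and $N-k$ copies of $D_{12}$.

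The exterior of this disk is the union of the exteriors of the summands, glued along solid tori whose cores are meridians. These solid tori lift to contractible sets in the infinite cyclic cover. By the Mayer--Vietoris sequence, the Alexander module is the direct sum of those of the summands. So the Alexander polynomial is
\[
(2t-1)^{N+k}(t-2)^{N-k}.
\]
The fundamental group determines this polynomial up to units and the substitution $t\mapsto t^{-1}$, which exchanges the two prime factors. Hence it determines the unordered pair $\{N+k,N-k\}$, and so it determines $k$.
\end{proof}

\end{document}
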